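\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,amsmath,amsthm,mathtools,geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\IR}{\mathbb{R}}
\DeclareMathOperator{\IE}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\DeclarePairedDelimiter\skal{\langle}{\rangle}
\newcommand{\bb}{{\boldsymbol{\beta}}}
\newcommand{\eins}{\mathbf{1}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\op}{\mathrm{op}}
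\newcommand{\row}{\mathrm{row}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\tilde}{\widetilde}
\numberwithin{equation}{section}

\title[Logarithmic Sobolev inequalities for exponential random graphs]{A sharp criterion for logarithmic Sobolev inequalities in exponential random graphs and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine exactly which exponential random graph models satisfy a (modified) logarithmic Sobolev inequality with a constant independent of the number of vertices. The subgraphs in the Hamiltonian and the signs of their coefficients are arbitrary. The inequalities hold if and only if the mean-field equations for the whole graph and for a single vertex have a unique, non-degenerate solution. For nonnegative interactions this is the entire subcritical phase, and it is also equivalent to rapid mixing. The vertex-weighted model is settled as well.

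We give applications to mixing times and to concentration of measure. Under the same criterion, the Glauber dynamics on the $N$ possible edges has cutoff at $(2\lambda)^{-1}N\log N$ with window $O(N)$ and an explicit $\lambda$. Moreover, higher order concentration inequalities hold, and subgraph counts obey a central limit theorem with a rate.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
A finite \emph{spin system} is a probability measure on a finite product space. A logarithmic Sobolev inequality whose constant does not grow with the number of sites is one of the strongest ways in which such a system can resemble a product measure. It controls both the speed of the Glauber dynamics and the fluctuations of functions of the spins.

Sambale and Sinulis \cite{SS20} proved such inequalities under a Dobrushin-type condition of \emph{weak dependence}, with the exponential random graph model (ERGM) as their leading example. Their condition bounds the absolute influences between the sites in the worst configuration. It therefore ignores cancellations between influences, and it pays for configurations which the system almost never visits.

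We remove both losses for the two random graph models of \cite{SS20}, and obtain a condition which is necessary and sufficient. We then return to the two applications treated there. For the Glauber dynamics of the ERGM, the upper bound on the mixing time becomes an asymptotic formula. For subgraph counts, the conditional central limit theorem becomes unconditional.

\subsection{The models}
All spin systems below are Gibbs measures $\mu\propto e^{H}$ on $\{0,1\}^{\cI}$, with $N=\abs{\cI}$ sites. The models depend on an integer $n$. An inequality is called \emph{uniform} if its constant does not depend on $n$. The letters $C,c$ denote positive constants independent of $n$, and $\ell(u)=e^u/(1+e^u)$.

\subsubsection{The exponential random graph model}
Let $\cI=\cI_n$ be the edge set of the complete graph on $\{1,\dots,n\}$. Fix $\bb\in\IR^s$ and simple graphs $G_i=(V_i,E_i)$, $i\le s$, without isolated vertices, where $G_1=K_2$. Put $e_i=\abs{E_i}$. The ERGM $\mu_\bb$ has the Hamiltonian
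\[
H(x)=\sum_{i=1}^s\beta_i\,n^{2-\abs{V_i}}N_{G_i}(x),
\]
where $N_G(x)$ counts the injective homomorphisms of $G$ into the graph $x$.

Let $\cW$ be the set of symmetric measurable functions $W:[0,1]^2\to[0,1]$, identified when they agree almost everywhere. Write $t(G,W)=\int\prod_{uv\in E(G)}W(z_u,z_v)\,dz$ and $\cH(W)=\sum_i\beta_it(G_i,W)$. Let $D\cH(W)$ be the symmetric kernel with $\frac{d}{d\epsilon}\cH(W+\epsilon U)|_{\epsilon=0}=\int D\cH(W)\,U$ for all bounded symmetric $U$. The \emph{mean-field map} is
\[
T(W)=\ell\big(2D\cH(W)\big).
\]
Its fixed points solve the Euler--Lagrange equation of the variational problem in \cite{CD13}. On constant functions, $T$ reduces to
\[
\phi(q)=\ell(2\Phi(q)),\qquad \Phi(q)=\sum_{i=1}^s\beta_ie_iq^{e_i-1}.
\]
By continuity, $\phi$ has a fixed point $p\in(0,1)$. Given such a $p$, define the \emph{vertex map}
\[
\psi(q)=\ell\Big(\sum_{i=1}^s\beta_i\sum_{u\in V_i}\deg(u)\,q^{\deg(u)-1}p^{\,e_i-\deg(u)}\Big).
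\]
It describes one vertex of degree about $qn$ in a graph which otherwise looks like the Erd\H{o}s--R\'enyi graph $G(n,p)$. Note that $\psi(p)=p$. We say that the model satisfies \emph{condition} (U) if
\begin{enumerate}[(U1)]
\item $T$ has only one fixed point in $\cW$, which is then a constant $p$;
\item $\phi'(p)<1$;
\item $p$ is the only fixed point of $\psi$ in $[0,1]$, and $\psi'(p)<1$.
\end{enumerate}
In this case we set
\begin{equation}\label{eq:lambda}
\lambda=1-\max\{\phi'(p),\psi'(p),0\}\in(0,1].
\end{equation}

\subsubsection{The vertex-weighted model}
The model of \cite{DEY17} has sites $\cI=\{1,\dots,n\}$ and Hamiltonian
\[
H(x)=\beta_0\sum_ix_i+\frac{\beta_1}{n}\sum_{i,j}x_ix_j+\frac{\beta_2}{n^2}\sum_{i,j,k}x_ix_jx_k .
\]
The parameters are real, and the sums run over ordered tuples of distinct indices. With this normalization the mean-field map is $\phi(q)=\ell(\beta_0+2\beta_1q+3\beta_2q^2)$.

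\subsection{Outline}
Section \ref{sec:mix} states the criterion for the modified logarithmic Sobolev inequality (Theorem \ref{thm:mlsi}), the cutoff result (Theorem \ref{thm:cutoff}) and a general theorem on signed influences (Theorem \ref{thm:general}). Section \ref{sec:com} states the logarithmic Sobolev inequality and the central limit theorem. The functional inequalities are established in Section \ref{sec:weak}. Sections \ref{sec:proofmix} and \ref{sec:proofcom} contain the remaining proofs. Results of \cite{SS20} are numbered as in the arXiv version.

\section{Mixing times}\label{sec:mix}
For $f:\{0,1\}^\cI\to\IR$ let $\partial_if(x)=f(x_{i+})-f(x_{i-})$, where $x_{i+}$ and $x_{i-}$ arise from $x$ by setting $x_i$ to $1$ and to $0$. Write $\nabla f=(\partial_if)_i$ and $\nabla^2f=(\partial_i\partial_jf)_{i,j}$. We use $\abs{\cdot}$ for the Euclidean norm and $\norm{\cdot}$ for the spectral norm of a matrix. Given the other spins, $x_i$ equals $1$ with probability $\pi_i(x)=\ell(\partial_iH(x))$. Put $v_i=\pi_i(1-\pi_i)$. The Glauber dynamics $(X_t)$ has the generator and Dirichlet form
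\[
Lf=\sum_i(\pi_i-x_i)\,\partial_if,\qquad \cE(f,g)=-\IE_\mu fLg=\sum_i\IE_\mu v_i\,\partial_if\,\partial_ig ,
\]
and the semigroup $P_t=e^{tL}$. Thus each site is updated at rate one. In \cite{SS20} the total rate is one, so times and the constant $\rho_0$ below have to be multiplied by $N$ to compare with that paper. We define
\[
d_n(t)=\max_xd_{\mathrm{TV}}(P_t(x,\cdot),\mu),\qquad \tmix(\epsilon)=\inf\{t:d_n(t)\le\epsilon\},\qquad\tmix=\tmix(1/e).
\]
\emph{Rapid mixing} means $\tmix=O(\log n)$. The modified logarithmic Sobolev inequality $\mathrm{mLSI}(\rho_0)$ reads
\[
\Ent_\mu(f)\le\frac{\rho_0}{2}\,\cE(f,\log f)\qquad\text{for all }f>0,
\]
where $\Ent_\mu(f)=\IE_\mu f\log(f/\IE_\mu f)$. It is equivalent to $\Ent_\mu(P_tf)\le e^{-2t/\rho_0}\Ent_\mu(f)$.

\begin{thm}\label{thm:mlsi}\leavevmode
\begin{enumerate}
\item The exponential random graph model satisfies a uniform $\mathrm{mLSI}$ if and only if condition \textup{(U)} holds.
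\item The vertex-weighted model satisfies a uniform $\mathrm{mLSI}$ if and only if $\phi$ has a unique fixed point $p$ and $\phi'(p)<1$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:cutoff}
Let $\mu_\bb$ be an ERGM satisfying \textup{(U)}, and let $\lambda$ be as in \eqref{eq:lambda}. Then
\[
1-Cn^{-2}e^{2\lambda t}\le d_n(t)\le Cne^{-\lambda t}\qquad\text{for }0\le t\le n^{1/3}.
\]
In particular, the Glauber dynamics has cutoff: for every $\epsilon\in(0,1)$,
\[
\tmix(\epsilon)=\frac{\log N}{2\lambda}+O_\epsilon(1).
\]
The spectral gap of $L$ converges to $\lambda$.
\end{thm}

Condition (U) can be checked explicitly in many cases.

\begin{cor}\label{cor:examples}\leavevmode
\begin{enumerate}
\item Let $\beta_2,\dots,\beta_s\ge0$. Then \textup{(U)} holds if and only if $\bb$ is \emph{subcritical}, that is, $\phi$ has a unique fixed point $p$ and $\phi'(p)<1$. In that case $\lambda=1-\phi'(p)$. Otherwise $\tmix\ge cn^{1/6}$. Hence rapid mixing is equivalent to a uniform $\mathrm{mLSI}$.
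\item Let each of $G_2,\dots,G_s$ be an even cycle or a complete bipartite graph. Then \textup{(U)} holds with $\lambda=1$ for all $\beta_1\in\IR$ and all $\beta_2,\dots,\beta_s\le0$.
\item The edge--triangle model \textup{(}$s=2$, $G_2=K_3$\textup{)} satisfies \textup{(U)} for all $\beta_1\in\IR$ and $-\frac43<\beta_2<\frac9{16}$.
\end{enumerate}
\end{cor}

We now compare these statements with earlier work.

In \cite[Theorems 2.1 and 3.1]{SS20}, the functional inequalities for the ERGM are proved under the assumption $\sum_i\abs{\beta_i}\binom{e_i}2<1$. For the edge--triangle model this reads $\abs{\beta_2}<\frac13$.

For nonnegative interactions, Bhamidi, Bresler and Sly \cite{BBS11} proved rapid mixing in the subcritical phase and exponentially slow mixing when $\phi$ has two attracting fixed points. Ganguly and Nam \cite{GN24} obtained a Poincar\'e inequality and Gaussian concentration throughout the subcritical phase. They list the logarithmic Sobolev inequality among the open problems for this phase. Theorems \ref{thm:mlsi} and \ref{thm:lsi} answer this question and need no monotonicity. We know of no earlier cutoff theorem for general ERGMs. Theorem \ref{thm:cutoff} is the counterpart of the result of \cite{LLP10} for the Curie--Weiss model.

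For mean-field diffusions, the relation between uniform logarithmic Sobolev inequalities and the limiting free energy is studied in \cite{DGPS23,BBD25,Mon26}. Our proof of necessity tests the inequality on nearly independent spins, as in that literature. Random graphs differ from these particle systems in having an intermediate scale: the $n-1$ edges at one vertex interact strongly, but they are invisible in the graphon limit. This is the reason for (U3). Metastability on this scale was found in \cite{BNN24}.

Two limitations should be mentioned. If some interactions are negative, we do not prove that rapid mixing alone implies (U). Also, (U1) cannot in general be read off from $\phi$ and $\psi$. In the edge--triangle model with very negative $\beta_2$, both maps are decreasing, yet the variational problem has non-constant maximizers \cite[Section 6]{CD13}.

The proof of Theorem \ref{thm:mlsi} rests on the following general result. Define the \emph{signed influence matrix} $A(x)$ and its worst-case version $J$ by
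\[
A_{ij}(x)=\partial_i\pi_j(x),\qquad J_{ij}=\max_x\abs{A_{ij}(x)}.
\]
For $\Lambda\subset\cI$, let $\Ent_\Lambda$ denote the entropy under $\mu$ conditioned on the spins outside $\Lambda$.

\begin{thm}\label{thm:general}
For all $\alpha,\delta>0$ and $K\ge1$ there are $C,\epsilon_0>0$ with the following property. Suppose that $\alpha\le\pi_i\le1-\alpha$ for all $i$, that the row and column sums of $J$ are at most $K$, that $\max_{i,j}J_{ij}\le\epsilon_0/\log(2N)$, and that
\begin{equation}\label{eq:signed}
\skal{g,A(x)g}\le(1-\delta)\abs g^2\qquad\text{for all }x\in\{0,1\}^\cI,\ g\in\IR^\cI .
\end{equation}
Then entropy tensorizes approximately:
\begin{equation}\label{eq:AT}
\Ent_\mu(f)\le C\sum_{i\in\cI}\IE_\mu\Ent_{\{i\}}(f)\qquad\text{for all }f\ge0 .
\end{equation}
\end{thm}

Where \cite[Theorem 2.2]{SS20} needs $\norm J<1$, condition \eqref{eq:signed} is one-sided and allows $\norm J$ to be large. The price is that each single influence must be small. Related results for Hamiltonians whose Hessian has small spectral norm are in \cite{AJKPV24}.

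The ERGM itself need not satisfy \eqref{eq:signed}. We apply Theorem \ref{thm:general} to a modified Hamiltonian which agrees with $H$ on graphs resembling $G(n,p)$. The uniqueness in (U1) and (U3) then lets us absorb the modification into the Dirichlet form.

\section{Concentration of measure}\label{sec:com}
The difference operator of \cite{SS20} is given by $\abs{\mathfrak df}^2=\sum_iv_i(\partial_if)^2$ for binary spins. The corresponding logarithmic Sobolev inequality $\mathrm{LSI}(\sigma^2)$ is
\[
\Ent_\mu(f^2)\le2\sigma^2\IE_\mu\abs{\mathfrak df}^2=2\sigma^2\cE(f,f)\qquad\text{for all }f .
\]

\begin{thm}\label{thm:lsi}
For an exponential random graph model, the following are equivalent:
\begin{enumerate}
\item condition \textup{(U)};
\item a uniform $\mathrm{LSI}$;
\item uniform approximate tensorization \eqref{eq:AT};
\item a uniform $\mathrm{mLSI}$.
\end{enumerate}
The same holds for the vertex-weighted model, with the condition of Theorem \textup{\ref{thm:mlsi}(2)} in place of \textup{(U)}.
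\end{thm}

The multilevel concentration inequalities of \cite[Theorems 3.2, 3.6 and 3.7]{SS20} assume only an LSI, so they now apply under (U). At first order they give
\[
\mu_\bb\big(\abs{f-\IE_{\mu_\bb}f}\ge t\big)\le2\exp\Big(-\frac{ct^2}{\max_x\abs{\nabla f(x)}^2}\Big).
\]
If $\abs{\partial_ef}\le a_e$ for all $e$, the denominator is at most $\sum_ea_e^2$. The bound of \cite{GN24} for the subcritical phase has $\max_ea_e\cdot\sum_ea_e$ in this place.

The central limit theorem for triangles in \cite[Corollary 3.3]{SS20} assumes a central limit theorem for the edge count. This assumption can be removed whenever the LSI holds.

\begin{cor}\label{cor:clt}
Assume \textup{(U)}. Let $G=(V,E)$ be a graph without isolated vertices, and let $Z$ be a centered Gaussian variable with variance $p(1-p)/(1-\phi'(p))$. Then, in the Wasserstein distance $d_W$ of order one,
\[
d_W\bigg(\frac{N_G-\IE_{\mu_\bb}N_G}{2\abs E\,p^{\abs E-1}n^{\abs V-2}\sqrt N},\,Z\bigg)\le Cn^{-1/2}.
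\]
\end{cor}

For nonnegative subcritical parameters, asymptotic normality is due to Fang, Liu, Shao and Zhao \cite{FLSZ26}. See also \cite{LLL26} for fluctuations under a Dobrushin condition. Corollary \ref{cor:clt} allows arbitrary signs outside the Dobrushin region.

\section{Weak dependence of the models}\label{sec:weak}
Throughout, $\alpha>0$ is such that $\alpha\le\pi_i\le1-\alpha$. In both models $\partial_iH=O(1)$, so $\alpha$ can be chosen independently of $n$. Consequently $\cE(f,f)$ is comparable to $\IE_\mu\abs{\nabla f}^2$. Each single measure with full support satisfies an LSI, so we may always assume that $n$ is large. Let $x^i$ be $x$ with the $i$-th spin flipped. We often use the identities
\begin{equation}\label{eq:rules}
\partial_i(fg)(x)=f(x)\,\partial_ig(x)+g(x^i)\,\partial_if(x),\qquad \IE_\mu(x_i-\pi_i)f=\IE_\mu v_i\,\partial_if .
\end{equation}

\subsection{Signed influences}
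The first lemma is a Bakry--\'Emery estimate with variable curvature, cf.\ \cite{BGL14,CFG22}. For Bochner-type and curvature arguments in spin systems, see \cite{BCDP06,GJMPPS26,CCZ26}.

\begin{lemma}\label{lem:bochner}
Let $\kappa(x)=1-\max_{\abs g=1}\skal{g,A(x)g}-\frac1{2\alpha}\max_i\sum_jA_{ij}(x)^2$. Then for all $f$,
\[
\abs{\nabla P_tf}^2(x)\le\IE_x\Big[\exp\Big(-2\int_0^t\kappa(X_s)\,ds\Big)\abs{\nabla f}^2(X_t)\Big].
\]
\end{lemma}

\begin{proof}
Write $g=\nabla f$ and $g_{ij}=\partial_i\partial_jf$. Since $g_j(x^i)=g_j+(1-2x_i)g_{ij}$, the product rule gives
\begin{equation}\label{eq:commute}
\partial_iLf=Lg_i-g_i+\sum_jA_{ij}\big(g_j+(1-2x_i)g_{ij}\big).
\end{equation}
Moreover, $L(g_i^2)-2g_iLg_i=\sum_j\abs{\pi_j-x_j}g_{ij}^2\ge\alpha\sum_jg_{ij}^2$. Therefore
\[
L\abs g^2-2\skal{g,\nabla Lf}\ge2\abs g^2-2\skal{g,Ag}+\sum_{i,j}\big(\alpha g_{ij}^2-2\abs{g_iA_{ij}g_{ij}}\big)\ge2\kappa\abs g^2 .
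\]
Thus $u_t=\abs{\nabla P_tf}^2$ satisfies $\frac d{dt}u_t\le(L-2\kappa)u_t$. The semigroup $e^{t(L-2\kappa)}$ preserves positivity, so $u_t\le e^{t(L-2\kappa)}u_0$. The Feynman--Kac formula yields the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
We use two known results on measures on $\{0,1\}^\cI$ with $\alpha\le\pi_i\le1-\alpha$.
\begin{enumerate}[(a)]
\item If $\norm J\le\frac12$, then \eqref{eq:AT} holds with a constant $C_0$ depending only on $\alpha$. This goes back to Marton \cite{Mar15}; see \cite[Theorem 4.1]{SS20}.
\item Suppose that the covariance matrix of the spins has norm at most $M$ under every conditioning on a subset of the spins, and let $\vartheta\in(0,1)$. Then there are $C_1,N_1$, depending only on $\alpha,M,\vartheta$, such that for $N\ge N_1$ and $f\ge0$,
\[
\Ent_\mu(f)\le C_1\IE_\Lambda\IE_\mu\Ent_\Lambda(f).
\]
Here $\Lambda$ is a uniformly random subset of $\cI$ of size $\lceil\vartheta N\rceil$. This is the uniform block factorization of Chen, Liu and Vigoda \cite[Section 2]{CLV21}. In their terms, the measure is $\alpha$-marginally bounded and $(2M/\alpha)$-spectrally independent, since the nonzero eigenvalues of their influence matrix are those of the correlation matrix minus the identity.
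\end{enumerate}
Put $J_*=\max J_{ij}$. If $\epsilon_0$ is small, then $\kappa\ge\delta-KJ_*/(2\alpha)\ge\delta/2$. Lemma \ref{lem:bochner} gives
\[
\Var_\mu(f)=2\int_0^\infty\cE(P_tf,P_tf)\,dt\le\frac1{2\delta}\IE_\mu\abs{\nabla f}^2 .
\]
Conditioning on some spins replaces $A(x)$ by a principal submatrix, so the same inequality holds for every conditioned measure. Taking $f$ linear, we see that (b) applies with $M=1/(2\delta)$. Choose $\vartheta=1/(16K)$. We may assume $N\ge\max(N_1,16K)$ and $J_*>0$, since otherwise (a) applies directly for small $\epsilon_0$.

Now $\abs\Lambda\le N/(8K)$. We compare with sampling with replacement \cite[Theorem 4]{Hoe63} and use $e^u\le1+2u$ on $[0,1]$. For each $i$ this gives
\[
\IE_\Lambda\exp\Big(\sum_{j\in\Lambda}\frac{J_{ij}}{J_*}\Big)\le\Big(1+\frac{2K}{NJ_*}\Big)^{\abs\Lambda}\le e^{1/(4J_*)},
\]
and the same holds for columns. Call $\Lambda$ bad if some row or column sum of $(J_{ij})_{i,j\in\Lambda}$ exceeds $\frac12$. This has probability at most $2Ne^{-1/(4J_*)}$, which is at most $1/(2C_1)$ for small $\epsilon_0$.

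If $\Lambda$ is not bad, we apply (a) to the conditional measures on $\Lambda$. If it is bad, we use $\IE_\mu\Ent_\Lambda(f)\le\Ent_\mu(f)$. Then (b) becomes
\[
\Ent_\mu(f)\le C_0C_1\sum_i\IE_\mu\Ent_{\{i\}}(f)+\tfrac12\Ent_\mu(f). \qedhere
\]
\end{proof}

For a two-point measure with masses at least $\alpha$ and $f\ge0$, one has $\Var(f)\le\Ent(f^2)\le C_\alpha\Var(f)$, by Jensen's inequality and \cite[Theorem A.2]{DSC96}. Also $\cE(f,\log f)\ge4\cE(\sqrt f,\sqrt f)$. Hence, up to factors depending only on $\alpha$,
\begin{equation}\label{eq:implications}
\eqref{eq:AT}\iff\mathrm{LSI}\implies\mathrm{mLSI}.
\end{equation}

\subsection{Three general lemmas}
The first lemma transfers an LSI from a modified Hamiltonian to the original one. The second is used to verify its hypothesis. The third will give the necessity of our conditions.

\begin{lemma}\label{lem:transfer}
Let $\mu\propto e^H$ and $\tilde\mu\propto e^{\tilde H}$ depend on $n$, with $\partial_iH$ and $\partial_i\tilde H$ uniformly bounded. Put $R=H-\tilde H$. Suppose that $\tilde\mu$ satisfies a uniform $\mathrm{LSI}$ and that, for some $\epsilon_n\to0$ and all $f$,
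\[
\IE_\mu f^2\big(\abs R+\abs{\nabla R}^2\big)\le C\IE_\mu\abs{\nabla f}^2+\epsilon_n\IE_\mu f^2 .
\]
Then $\mu$ satisfies a uniform $\mathrm{LSI}$.
\end{lemma}

\begin{proof}
Let $Z=\IE_{\tilde\mu}e^R=1/\IE_\mu e^{-R}$. Jensen's inequality and the hypothesis with $f=1$ give $\log Z\le\IE_\mu R\le\epsilon_n$. Given $f$, put $\tilde f=Z^{-1/2}e^{R/2}f$, so that $\tilde f^2\tilde\mu=f^2\mu$. Then
\[
\Ent_\mu(f^2)=\Ent_{\tilde\mu}(\tilde f^2)-\IE_\mu f^2R+(\log Z)\IE_\mu f^2 .
\]
Since $\partial_iR$ is bounded, \eqref{eq:rules} gives $\IE_{\tilde\mu}\abs{\nabla\tilde f}^2\le C\IE_\mu(\abs{\nabla f}^2+f^2\abs{\nabla R}^2)$. It follows that
\begin{equation}\label{eq:defective}
\Ent_\mu(f^2)\le C\IE_\mu\abs{\nabla f}^2+C\epsilon_n\IE_\mu f^2 .
\end{equation}
It remains to remove the last term, which is a standard step. If $\mu(g\neq0)\le\frac12$, then $\Ent_\mu(g^2)\ge(\log2)\IE_\mu g^2$. For large $n$, \eqref{eq:defective} thus gives $\IE_\mu g^2\le C\IE_\mu\abs{\nabla g}^2$. Apply this to the positive and negative parts of $f$ minus a median, to get $\Var_\mu(f)\le C\IE_\mu\abs{\nabla f}^2$. Now combine this bound and \eqref{eq:defective} with Rothaus' inequality $\Ent_\mu(f^2)\le\Ent_\mu((f-\IE_\mu f)^2)+2\Var_\mu(f)$, see \cite[Section 5.1]{BGL14}.
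\end{proof}

\begin{lemma}\label{lem:hardy}
Let $\emptyset\ne\Lambda\subset\cI$ and $\eta\in(0,1]$. For $i\in\Lambda$, let $h_i$ be functions with $\abs{h_i}\le1$ and $\abs{\partial_ih_i}\le\eta$. Put $Z=\abs\Lambda^{-1}\sum_{i\in\Lambda}(x_i-\pi_i)h_i$. Then for all $f$,
\[
\IE_\mu f^2Z\le2\eta\IE_\mu f^2+\frac2{\eta\abs\Lambda}\sum_{i\in\Lambda}\IE_\mu(\partial_if)^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:rules}, $\IE_\mu(x_i-\pi_i)h_if^2=\IE_\mu v_i\,\partial_i(f^2h_i)$, and
\[
\abs{\partial_i(f^2h_i)}\le\eta f^2+2\abs f\abs{\partial_if}+(\partial_if)^2\le2\eta f^2+\tfrac2\eta(\partial_if)^2. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:test}
Let $\mu$ satisfy $\mathrm{mLSI}(\rho_0)$. Then
\begin{equation}\label{eq:subgauss}
\log\IE_\mu e^{\skal{w,x-\IE_\mu x}}\le\rho_0\abs w^2/2\qquad\text{for all }w\in\IR^\cI .
\end{equation}
If $\nu$ is a Gibbs measure whose conditional probabilities $\pi_i^\nu$ lie in $[\alpha,1-\alpha]$, then
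\begin{equation}\label{eq:test}
\abs{\IE_\nu x-\IE_\mu x}^2\le\frac{2\rho_0^2}\alpha\sum_i\IE_\nu(\pi_i^\nu-\pi_i)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $F=\skal{w,x}$. Since $v_i\le\min(\pi_i,1-\pi_i)$, we have $\cE(e^F,F)\le\abs w^2\IE_\mu e^F$. The Herbst argument gives \eqref{eq:subgauss}. Let $f=d\nu/d\mu$. The variational formula for the entropy and \eqref{eq:subgauss} give $\abs{\IE_\nu x-\IE_\mu x}^2\le2\rho_0\Ent_\mu(f)\le\rho_0^2\,\cE(f,\log f)$. Finally,
\[
\cE(f,\log f)=\sum_i\IE_\nu(\pi_i^\nu-\pi_i)\big(\ell^{-1}(\pi_i^\nu)-\ell^{-1}(\pi_i)\big),
\]
and $\ell^{-1}$ is $(2/\alpha)$-Lipschitz on $[\alpha,1-\alpha]$.
\end{proof}

\subsection{The influence matrix of the exponential random graph model}
In this subsection $p$ is any fixed point of $\phi$, and $v=p(1-p)$. We identify $g\in\IR^\cI$ with a symmetric $n\times n$ matrix with zero diagonal; $\abs g$ remains the norm in $\IR^\cI$. Put
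\[
\norm g_\row=\max_a\Big(\frac1n\sum_bg_{ab}^2\Big)^{1/2},\qquad\text{so that}\quad\abs g\le n\norm g_\row .
\]
For kernels, $\norm\cdot_2$ is the $L^2$ norm and $\norm\cdot_\op$ is the norm as an operator on $L^2$. A matrix $g$ defines a step kernel $W_g$ on $[0,1]^2$, with $\norm{W_g}_\op=\norm g/n$. Let $\xi_e=x_e-p$, and set
\begin{gather*}
d_a=\frac1n\sum_b\xi_{ab},\qquad m=\frac1n\sum_ad_a,\qquad y_a=d_a-m,\\
\theta=\frac{\norm\xi}n,\qquad\gamma=\frac{(\tr\xi^4)^{1/4}}n,\qquad\Delta=\theta+\max_a\abs{d_a}.
\end{gather*}
Since $cn^2\le\tr\xi^2\le n^2$, we have
\begin{equation}\label{eq:norms}
cn^{-1/2}\le\theta\le\gamma\le\theta^{1/2}\le1,\qquad m^2+\frac1n\sum_ay_a^2=\frac1n\sum_ad_a^2\le\theta^2 .
\end{equation}
In particular, errors of order $1/n$ are $O(\theta^2)$.

For a graph $F$ without isolated vertices, define the multilinear polynomial
\[
S_F=n^{2-\abs{V(F)}}\sum_{\substack{z:V(F)\to\{1,\dots,n\}\\ \text{injective}}}\ \prod_{uw\in E(F)}\xi_{z_uz_w}.
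\]
Let $\omega_{ef}=n^{-1}$ if the edges $e,f$ intersect, and $\omega_{ef}=n^{-2}$ otherwise. Counting terms gives
\begin{equation}\label{eq:tame}
S_F=O(n^2),\qquad\partial_eS_F=O(1),\qquad\partial_e\partial_fS_F=O(\omega_{ef}),
\end{equation}
and the same bounds hold for $H$. The row sums of $\omega$ are bounded, so a matrix with entries $O(\omega_{ef})$ has bounded norm. A \emph{star} is a graph $K_{1,k}$ with $k\ge1$.

\begin{lemma}\label{lem:counting}\leavevmode
\begin{enumerate}
\item For $W,W'\in\cW$ we have $\norm{T(W)-T(W')}_2\le C\norm{W-W'}_\op$.
\item If $F$ is not a star, then $\abs{S_F}\le Cn^2\gamma^2$ and $\norm{\nabla S_F}_\row\le C\theta$. If in addition $F$ has at least three edges, then $\norm{\nabla^2S_F}\le C\theta$.
\item The polynomial $Q=S_{C_4}$ satisfies $Q=n^2\gamma^4+O(n)$, $\abs{\nabla Q}\le Cn\gamma^3$ and $\norm{\nabla Q}_\row+\norm{\nabla^2Q}\le C\gamma^2$.
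\end{enumerate}
\end{lemma}

\begin{proof}
We use a variant of the counting lemma of graph limit theory \cite{Lov12}. Place a kernel $U$ on an edge $kl$ of a simple graph. Place kernels $g,g'$ on two other edges which do not meet each other in $k$ or $l$, and kernels bounded by $1$ on the remaining edges. Then the integral of the product has absolute value at most
\begin{equation}\label{eq:count}
\norm U_\op\norm g_2\norm{g'}_2 .
\end{equation}
Indeed, freeze all variables except $z_k$ and $z_l$. Up to a frozen factor, the integrand is $f_1(z_k)U(z_k,z_l)f_2(z_l)$, where neither $f_1$ nor $f_2$ involves both $g$ and $g'$. Bound its integral by $\norm U_\op\norm{f_1}_2\norm{f_2}_2$, and apply the Cauchy--Schwarz inequality in the frozen variables. The same proof works if $g'$ is absent.

(1) Test $D\cH(W)-D\cH(W')$ against a kernel $g$, and replace $W$ by $W'$ one edge at a time. Each term is bounded by \eqref{eq:count} with $U=W-W'$. It remains to note that $\ell$ is Lipschitz.

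(2) Dropping injectivity changes $n^{-2}S_F$ and $\partial_eS_F$ by $O(1/n)$. It changes $\skal{g,\nabla^2S_F\,g}$ by $O(\abs g^2/n)$. To see the latter, bound the product of the two entries of $g$ by the sum of their squares, and recall that $g$ vanishes on the diagonal. We may therefore sum over all maps $z$.

If $F$ is a matching with $k\ge2$ edges, then $n^{-2}S_F$ becomes $m^k$, and $\abs m^k\le\gamma^2$. Otherwise choose two adjacent edges and freeze the variables outside them. What remains is $n^{-3}\sum_{b,c}(\xi D\xi)_{bc}M_{bc}$, where $D$ is diagonal and all entries of $D$ and $M$ are bounded by $1$. This is at most $n^{-2}\norm{\xi D\xi}_{\mathrm{HS}}\le\gamma^2$, by H\"older's inequality for Schatten norms.

For the gradient, fix $a$ and a vector $h$ with $\frac1n\sum_bh_b^2=1$. Then $\frac1n\sum_bh_b\,\partial_{ab}S_F$ is a sum over oriented edges $uw$ of $F$. Each term is an average with $z_u=a$ in which $h_{z_w}$ replaces $\xi_{z_uz_w}$. As $F$ is not a star, it has an edge $kl$ avoiding $u$. Freezing the other variables as above bounds the term by $\theta$.

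Finally, $n^{-2}\skal{g,\nabla^2S_F\,g}$ is a sum of averages in which $g$ replaces $\xi$ on two distinct edges of $F$. If these edges meet in a vertex $u$, let $kl$ be an edge avoiding $u$. If they are disjoint, let $kl$ be any third edge. Then \eqref{eq:count} gives the bound $\theta\norm{W_g}_2^2=2\theta\abs g^2/n^2$.

(3) Dropping injectivity gives $Q=n^2\gamma^4+O(n)$ and
\begin{gather*}
\partial_{ab}Q=8n^{-2}(\xi^3)_{ab}+O(1/n),\\
\skal{g,\nabla^2Q\,g}=n^{-2}\big(8\tr(g^2\xi^2)+4\tr(g\xi g\xi)\big)+O(\abs g^2/n).
\end{gather*}
Both traces are at most $2\norm\xi^2\abs g^2$ in absolute value. Each row of $\xi^3$ has length at most $\norm\xi^2\sqrt n$. Also $\norm{\xi^3}_{\mathrm{HS}}\le\norm\xi\,\norm{\xi^2}_{\mathrm{HS}}\le n^3\gamma^3$. The error $O(1)$ in $\abs{\nabla Q}$ is harmless, since $\tr\xi^4\ge(\tr\xi^2)^2/n$ gives $n\gamma^3\ge n\gamma^4\ge c$.
\end{proof}

Next we separate the stars from the rest of the Hamiltonian. Define
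\[
r_0(d)=\tfrac12\Phi'(p)\,d^2,\qquad r_1(d)=\sum_{i=1}^s\beta_i\sum_{u\in V_i}\sum_{k\ge2}\binom{\deg(u)}kp^{\,e_i-k}d^k .
\]
By the binomial theorem,
\begin{equation}\label{eq:psi}
\psi(p+d)=\ell\big(2\Phi(p)+r_1'(d)\big),\qquad v\,r_1''(0)=\psi'(p),\qquad2v\,r_0''=\phi'(p).
\end{equation}
Call a function \emph{negligible} if it is a constant plus a combination of a fixed finite family of the $S_F$ with coefficients $O(1/n)$. We claim that
\begin{equation}\label{eq:decomp}
H=2\Phi(p)\sum_ex_e+n^2r_0(m)+n\sum_ar_1(y_a)+S+H_0 .
\end{equation}
Here $H_0$ is negligible, and $S$ is a fixed linear combination of polynomials $S_F$ in which each $F$ has at least three edges and is not a star.

To prove this, let $\hat S_F$ be defined like $S_F$ without the injectivity. Group the maps $z$ by their coincidences and use $\xi_e^2=(1-2p)\xi_e+v$. This shows that $\hat S_F-S_F$ is negligible. Expanding $x=p+\xi$, we obtain up to a negligible function
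\[
H=\sum_i\beta_i\sum_{\emptyset\neq F\subset E_i}p^{\,e_i-\abs F}\hat S_F .
\]
The quantity $n^{-2}\hat S_F$ is multiplicative over the components of $F$, and equals $\frac1n\sum_ad_a^k$ for $F=K_{1,k}$. So single edges give the linear term, and the other stars give $n\sum_ar_1(d_a)$. For $k\ge3$, the difference $n\sum_a(d_a^k-y_a^k)$ is a combination of $\hat S_F$ with $F$ disconnected and having $k$ edges. For $k=2$ it equals $n^2m^2$. Hence every pair of edges of $G_i$, adjacent or not, contributes $\beta_ip^{e_i-2}n^2m^2$. These contributions add up to $n^2r_0(m)$, which proves \eqref{eq:decomp}.

To differentiate \eqref{eq:decomp} we use a discrete chain rule. Let $Y$ be a bounded vector of multilinear polynomials with $\abs{\partial_eY}\le\delta_e\le\delta$ and $\abs{\partial_e\partial_fY}\le\delta_{ef}$, and let $\Psi$ be a fixed smooth function. Integration over the edges and two-dimensional faces of $[0,1]^\cI$ gives, for $e\neq f$,
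\begin{equation}\label{eq:chain}
\begin{split}
\partial_e\Psi(Y)&=D\Psi(Y)\,\partial_eY+O(\delta_e^2),\\
\partial_e\partial_f\Psi(Y)&=D\Psi(Y)\,\partial_e\partial_fY+D^2\Psi(Y)(\partial_eY,\partial_fY)+O\big(\delta(\delta_e\delta_f+\delta_{ef})\big).
\end{split}
\end{equation}
Let $\Pi_0$ be the orthogonal projection of $\IR^\cI$ onto the constant vectors. Let $\Pi_1$ be the orthogonal projection onto $\{(h_a+h_b)_{ab}:\sum_ah_a=0\}$. We have $\partial_em=2n^{-2}$ and $\partial_ey_a=n^{-1}\eins_{a\in e}-2n^{-2}$. A direct computation shows that the matrix $B=(\sqrt n\,\partial_ey_a)_{a,e}$ satisfies $B^TB=(1-\frac2n)\Pi_1$. Also $n\sum_a\abs{\partial_ey_a\,\partial_fy_a}=O(\omega_{ef})$. Thus \eqref{eq:chain} gives
\begin{align}
\partial_{ab}H&=2\Phi(p)+2r_0'(m)+r_1'(y_a)+r_1'(y_b)-\frac2n\sum_cr_1'(y_c)+\partial_{ab}S+O(1/n),\label{eq:grad}\\
\nabla^2H&=M+\nabla^2S+O(1/n),\qquad M=2r_0''(m)\,\Pi_0+B^T\diag\big(r_1''(y_a)\big)B .\label{eq:hess}
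\end{align}
Errors in matrix identities are measured in spectral norm, and they include the diagonal entries. Since $A_{ef}=v_f\,\partial_e\partial_fH+O(\omega_{ef}^2)$, we also have
\begin{equation}\label{eq:AV}
A=\nabla^2H\,\diag(v_e)+O(1/n).
\end{equation}
The factor $v_e$ may be far from $v$ for individual edges, but only its row averages matter. Indeed, $M=M(\Pi_0+\Pi_1)$, and $\abs{(\Pi_0+\Pi_1)h}^2\le\frac Cn\sum_a(\sum_bh_{ab})^2$ for $h\in\IR^\cI$. By the Cauchy--Schwarz inequality, $\norm{M\diag(g)}\le C\norm M\norm g_\row$. Take $g_e=v_e-v$, so that $\abs{g_e}\le\abs{\partial_eH-2\Phi(p)}$. We obtain
\begin{equation}\label{eq:AM}
\norm{A-vM}\le C\norm M\,\norm{\nabla H-2\Phi(p)}_\row+\norm{\nabla^2S}+O(1/n).
\end{equation}
Formulas \eqref{eq:grad}--\eqref{eq:AM} remain valid if, in \eqref{eq:decomp}, we replace $r_0,r_1$ by other fixed smooth functions and $S$ by any function satisfying \eqref{eq:tame}.

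\begin{lemma}\label{lem:structure}
Let $A_*=\phi'(p)\Pi_0+\psi'(p)\Pi_1$. For every graph $x$ and every vertex $a$,
\begin{gather}
\frac1n\sum_{b\neq a}\big(\pi_{ab}-\psi(p+d_a)\big)^2\le C\theta^2,\qquad\frac1N\sum_e(\pi_e-p)^2\le C\theta^2,\label{eq:row}\\
\norm{A(x)-A_*}\le C\Delta(x).\label{eq:Astar}
\end{gather}
\end{lemma}

\begin{proof}
On bounded intervals, $\abs{r_j'(d)}\le C\abs d$. By \eqref{eq:grad}, \eqref{eq:norms} and Lemma \ref{lem:counting}(2), the function $b\mapsto\partial_{ab}H-2\Phi(p)-r_1'(d_a)$ has mean square $O(\theta^2)$. With \eqref{eq:psi} this gives the first bound in \eqref{eq:row}. The second follows by averaging over $a$. The same estimate shows $\norm{\nabla H-2\Phi(p)}_\row\le C\Delta$. Since $\norm{vM-A_*}\le C\Delta$ by \eqref{eq:psi}, inequality \eqref{eq:Astar} follows from \eqref{eq:AM}.
\end{proof}

\subsection{Sufficiency of condition (U)}
We first construct the modified Hamiltonian. This step uses only the two derivative conditions in (U).

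\begin{proposition}\label{prop:modify}
Assume \textup{(U)}. There are $\eta>0$ and Hamiltonians $\tilde H$ with $\partial_e\tilde H=O(1)$ such that $\tilde\mu\propto e^{\tilde H}$ satisfies a uniform $\mathrm{LSI}$ and, for large $n$, the difference $R=H-\tilde H$ satisfies
\begin{equation}\label{eq:R}
\abs R+\abs{\nabla R}^2\le C\Big(n^2\eins_{\theta>\eta}+n\sum_a\eins_{\abs{d_a}>\eta}\Big).
\end{equation}
\end{proposition}

\begin{proof}
Let $\epsilon>0$ be small. Until $\epsilon$ is fixed, constants $C$ do not depend on it, while the $O(\cdot)$ terms may. Let $\zeta:\IR\to[0,1]$ be smooth, equal to $1$ on $[-\epsilon,\epsilon]$ and supported in $[-2\epsilon,2\epsilon]$. For $j=0,1$ define $\tilde r_j$ by $\tilde r_j''=\zeta r_j''$ and $\tilde r_j(0)=\tilde r_j'(0)=0$. Then $\tilde r_j=r_j$ on $[-\epsilon,\epsilon]$, and everywhere
\begin{equation}\label{eq:rtilde}
\abs{\tilde r_j'}\le C\epsilon,\qquad-C\le\tilde r_j''\le\max\{r_j''(0),0\}+C\epsilon .
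\end{equation}
Choose a smooth $\chi:\IR\to[0,1]$ which equals $1$ on $(-\infty,u_0]$ for some $u_0>0$, vanishes on $[\epsilon^4,\infty)$, and satisfies $\abs{u\chi'(u)}+\abs{u^2\chi''(u)}\le\epsilon$. A slowly varying function of $\log u$ will do. Let $\tilde H$ be given by \eqref{eq:decomp} with $r_0,r_1,S$ replaced by
\[
\tilde r_0,\qquad\tilde r_1,\qquad\tilde S=\chi(Q/n^2)\,S .
\]
Apply \eqref{eq:chain} to $Y=n^{-2}(Q,S)$. It shows that $\tilde S$ satisfies \eqref{eq:tame} and that, with $\chi$ and its derivatives evaluated at $Q/n^2$,
\begin{align*}
\partial_e\tilde S&=\chi\,\partial_eS+n^{-2}\chi'S\,\partial_eQ+O(1/n),\\
\nabla^2\tilde S&=\chi\nabla^2S+n^{-2}\chi'\big(S\nabla^2Q+\nabla S\,\nabla Q^T+\nabla Q\,\nabla S^T\big)+n^{-4}\chi''S\,\nabla Q\,\nabla Q^T+O(1/n).
\end{align*}
Recall that $Q/n^2=\gamma^4+O(1/n)$. For large $n$ we therefore have $\chi\theta\le2\epsilon$, $\abs{\chi'}\le2\epsilon\gamma^{-4}$ and $\abs{\chi''}\le4\epsilon\gamma^{-8}$. When we insert the bounds of Lemma \ref{lem:counting} and use $\theta\le\gamma$, all powers of $\gamma$ cancel. Hence, for every graph $x$,
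\[
\norm{\nabla\tilde S}_\row+\norm{\nabla^2\tilde S}\le C\epsilon .
\]
By \eqref{eq:grad} and \eqref{eq:rtilde}, $\norm{\nabla\tilde H-2\Phi(p)}_\row\le C\epsilon$. So \eqref{eq:AM} gives $\norm{\tilde A-v\tilde M}\le C\epsilon$ for the matrices associated with $\tilde H$. Using \eqref{eq:rtilde} and \eqref{eq:psi}, we get
\begin{align*}
\skal{g,\tilde A(x)g}&\le\max\{\phi'(p),0\}\abs{\Pi_0g}^2+\max\{\psi'(p),0\}\abs{\Pi_1g}^2+C\epsilon\abs g^2\\
&\le(1-\lambda+C\epsilon)\abs g^2 .
\end{align*}
Fix $\epsilon$ with $C\epsilon\le\lambda/2$. Since $\tilde A_{ef}=O(\omega_{ef})$, Theorem \ref{thm:general} applies for large $n$. By \eqref{eq:implications}, $\tilde\mu$ satisfies a uniform LSI.

Now choose $\eta\le\epsilon/3$ with $\eta^2\le u_0/2$. We always have $\abs R+\abs{\nabla R}^2=O(n^2)$, so it suffices to prove \eqref{eq:R} when $\theta(x)\le\eta$. Let $D=\{a:\abs{d_a(x)}>\eta\}$. At $x$ and at all its neighbors $x^e$ we have $\abs m\le\epsilon$, $Q/n^2\le u_0$, and $\abs{y_a}\le\epsilon$ for $a\notin D$. At these points,
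\[
R=n\sum_{a\in D}(r_1-\tilde r_1)(y_a).
\]
Thus $\abs{R(x)}\le Cn\abs D$ and $\abs{\partial_eR(x)}\le C(\eins_{e\cap D\neq\emptyset}+\abs D/n)$. This gives \eqref{eq:R}.
\end{proof}

\begin{proposition}\label{prop:sufficient}
If \textup{(U)} holds, then $\mu=\mu_\bb$ satisfies a uniform $\mathrm{LSI}$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:modify} and Lemma \ref{lem:transfer}, it suffices to show that for each $\eta>0$ and all $f$,
\begin{align}
n^2\IE_\mu f^2\eins_{\theta>\eta}&\le C_\eta\big(\IE_\mu\abs{\nabla f}^2+n^{-2}\IE_\mu f^2\big),\label{eq:global}\\
n\sum_a\IE_\mu f^2\eins_{\abs{d_a}>\eta}&\le C_\eta\big(\IE_\mu\abs{\nabla f}^2+n^{-2}\IE_\mu f^2\big).\label{eq:vertex}
\end{align}

\emph{Step 1: approximate fixed points.} Let $Y=(x_e-\pi_e(x))_e$. We claim that for each $\eta'>0$ there is $c'>0$ such that, for large $n$, $\theta\ge\eta'$ implies $\norm Y\ge c'n$.

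Otherwise there are graphs $x_k$ on $n_k\to\infty$ vertices with $\theta\ge\eta'$ and $\norm Y/n_k\to0$. Off the diagonal blocks, $T(W_x)$ and the step kernel of $(\pi_e(x))_e$ differ by $O(1/n)$. So the kernels $W_k=W_{x_k}$ satisfy $\norm{W_k-T(W_k)}_\op\to0$. By the compactness theorem of Lov\'asz and Szegedy \cite[Theorem 9.23]{Lov12}, a subsequence converges in cut norm to some $W\in\cW$ after measure preserving rearrangements. For kernels bounded by $1$, we have $\norm U_\op^4\le t(C_4,U)\le4\norm U_\square$, so the convergence also holds in operator norm. The map $T$ commutes with rearrangements, and Lemma \ref{lem:counting}(1) gives $W=T(W)$. By (U1), $W=p$. Then $\theta(x_k)\to0$ along the subsequence, a contradiction.

\emph{Step 2: proof of \eqref{eq:global}.} Apply Lemma \ref{lem:hardy} with $\Lambda=\cI$ and $h_{ab}=n^{-2}(Y^3)_{ab}$. Flipping $x_{ab}$ changes $Y_{ab}$ by $1$ and every other coordinate of $Y$ by $O(1/n)$. Hence $\partial_{ab}h_{ab}=O(1/n)$. Moreover,
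\[
Z=\frac{\tr Y^4}{2Nn^2}\ge\Big(\frac{\norm Y}n\Big)^4 .
\]
By Step 1, $Z\ge c_1>0$ on $\{\theta\ge\eta^2/2\}$. With parameter $c_1/4$, the lemma gives $n^2\IE_\mu F^2\le C\IE_\mu\abs{\nabla F}^2$ for every $F$ supported in this set.

Take $F=fu$ with $u=\min\{1,(2\gamma^4/\eta^4-1)_+\}$. By \eqref{eq:norms}, $F$ has the required support and $u=1$ on $\{\theta>\eta\}$. Since $\partial_e(\gamma^4)=O(n^{-2})$, we have $\abs{\nabla F}^2\le2\abs{\nabla f}^2+Cn^{-2}f^2$. This proves \eqref{eq:global}.

\emph{Step 3: proof of \eqref{eq:vertex}.} Since $\psi(0)>0$ and $\psi(1)<1$, condition (U3) gives $(q-p)(\psi(q)-q)\le-c(q-p)^2$ on $[0,1]$. Note that $p+d_a\in[0,1]$. By \eqref{eq:row},
\[
Ld_a=\frac1n\sum_{b\neq a}(\pi_{ab}-x_{ab})=\psi(p+d_a)-(p+d_a)+O(\theta),
\]
and therefore
\begin{equation}\label{eq:drift}
d_a\,Ld_a\le-c\,d_a^2+C\theta\abs{d_a}.
\end{equation}
Apply Lemma \ref{lem:hardy} to the set $\Lambda$ of edges at $a$, with $h_e=d_a$. Then $Z=-\frac n{n-1}d_aLd_a$ and $\abs Z\le1$. By \eqref{eq:drift} there are $c_2,\eta'\in(0,1)$ such that $Z\ge c_2-2\cdot\eins_{\theta>\eta'}$ on $\{\abs{d_a}\ge\eta/2\}$. Put $u=\min\{1,(2\abs{d_a}/\eta-1)_+\}$. The lemma, applied to $fu^2$ with parameter $c_2/4$, gives
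\[
\IE_\mu f^2u^4\le\frac Cn\sum_{b\neq a}\IE_\mu\big(\partial_{ab}(fu^2)\big)^2+C\IE_\mu f^2\eins_{\theta>\eta'} .
\]
Here $(\partial_{ab}(fu^2))^2\le2(\partial_{ab}f)^2+Cf^2(n^{-2}u^2+n^{-4})$. For any constant $C$ we have $Cn^{-2}u^2\le\frac12u^4+C'n^{-4}$, so this term can be absorbed on the left. Thus
\[
\IE_\mu f^2\eins_{\abs{d_a}>\eta}\le\frac Cn\sum_{b\neq a}\IE_\mu(\partial_{ab}f)^2+C\IE_\mu f^2\eins_{\theta>\eta'}+Cn^{-4}\IE_\mu f^2 .
\]
Multiply by $n$, sum over $a$, and use \eqref{eq:global} with $\eta'$. This proves \eqref{eq:vertex}.
\end{proof}

\subsection{Necessity of condition (U)}

\begin{proposition}\label{prop:necessary}
If $\mu=\mu_\bb$ satisfies a uniform $\mathrm{mLSI}$, then \textup{(U)} holds. Moreover,
\begin{equation}\label{eq:equilibrium}
\abs{\IE_\mu x_e-p}\le Cn^{-1/2}\qquad\text{and}\qquad\IE_\mu\exp(cn^2\theta^2)\le e^{Cn}.
\end{equation}
\end{proposition}

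\begin{proof}
Let $p$ be any fixed point of $\phi$. Decrease $\alpha$ so that $\psi$ and all $T(W)$ take values in $(\alpha,1-\alpha)$. By symmetry, $p_n=\IE_\mu x_e$ does not depend on $e$.

Consider a measure satisfying \eqref{eq:subgauss}. For a unit vector $h\in\IR^n$, the quantity $\skal{h,(x-\IE x)h}$ is a linear function of $x$ whose coefficient vector has length at most $\sqrt2$. A union bound over a $\frac14$-net of the sphere, of size at most $9^n$, shows that $\norm{x-\IE x}>C\sqrt n+t$ has probability at most $2e^{-ct^2}$. This applies both to $\mu$ and to $\nu=G(n,p)$. In particular $\IE_\nu\theta^2\le C/n$. Then \eqref{eq:test} and \eqref{eq:row} give $(p_n-p)^2\le C/n$. As $n\theta\le\norm{x-\IE_\mu x}+n\abs{p_n-p}$, we obtain \eqref{eq:equilibrium}.

Next let $W\in\cW$ take values in $[\alpha,1-\alpha]$. Let $\nu$ have independent edges, with probabilities given by the averages of $W$ over the blocks of the $n\times n$ grid. These averages converge to $W$ in $L^2$. By the previous paragraph, $\norm{W_x-W}_\op\to0$ in $\nu$-probability. Divide \eqref{eq:test} by $N$ and let $n\to\infty$. Lemma \ref{lem:counting}(1) yields
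\[
\norm{W-p}_2\le C\norm{W-T(W)}_2 .
\]
This proves (U1). For constants it reads $\abs{q-p}\le C\abs{q-\phi(q)}$, so $\phi'(p)\neq1$. Since $\phi(q)-q$ changes sign from positive to negative at its only zero, (U2) follows.

Finally, let $q\in[\alpha,1-\alpha]$ and define $\nu$ as follows. The edges at vertex $1$ are independent and present with probability $q$. Independently of them, the other edges are distributed according to $\mu$ conditioned on vertex $1$ being isolated. Since $\partial_eH=O(1)$, we have $\nu\le e^{Cn}\mu$. By \eqref{eq:equilibrium}, $\theta\to0$ in $\nu$-probability. Also $p+d_1\to q$ in $\nu$-probability.

If $1\notin e$, then $\abs{\pi_e^\nu-\pi_e}\le C\sum_b\omega_{e,1b}=O(1/n)$. These edges contribute $O(1)$ to the sum in \eqref{eq:test}. By \eqref{eq:row}, the edges at vertex $1$ contribute $n(q-\psi(q))^2+o(n)$. The left-hand side of \eqref{eq:test} is at least $(n-1)(q-p_n)^2$. Hence $\abs{q-p}\le C\abs{q-\psi(q)}$, and (U3) follows in the same way.
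\end{proof}

\subsection{The vertex-weighted model}

\begin{proposition}\label{prop:vw}
If $\phi$ has a unique fixed point $p$ and $\phi'(p)<1$, then the vertex-weighted model satisfies a uniform $\mathrm{LSI}$. Conversely, a uniform $\mathrm{mLSI}$ implies this condition.
\end{proposition}

\begin{proof}
Let $\bar x=\frac1n\sum_ix_i$ and $r(q)=\beta_0q+\beta_1q^2+\beta_2q^3$. Then $H=nr(\bar x)+H_0$, where $H_0$ is a quadratic polynomial in $\bar x$ with bounded coefficients. In particular $\pi_i=\phi(\bar x)+O(1/n)$.

Assume a uniform mLSI, and decrease $\alpha$ so that $\phi$ takes values in $(\alpha,1-\alpha)$. Applying \eqref{eq:test} to independent spins with mean $q\in[\alpha,1-\alpha]$ gives $\abs{q-\IE_\mu x_1}\le C\abs{q-\phi(q)}+o(1)$. Taking $q$ to be a fixed point $p$ shows $\IE_\mu x_1\to p$. Thus $\abs{q-p}\le C\abs{q-\phi(q)}$, and the condition follows as before.

Conversely, assume the condition. With $\zeta$ as in Proposition \ref{prop:modify}, let $\tilde r$ agree with $r$ near $p$ and satisfy $\tilde r''=\zeta(\cdot-p)\,r''$. Put $\tilde H=n\tilde r(\bar x)+H_0$. For $i\ne j$,
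\[
\tilde A_{ij}=n^{-1}\ell'(\tilde r'(\bar x))\,\tilde r''(\bar x)+O(n^{-2}),\qquad\text{where}\quad\ell'(\tilde r')\,\tilde r''\le\max\{\phi'(p),0\}+C\epsilon .
\]
So Theorem \ref{thm:general} applies to $\tilde H$ for small $\epsilon$. The difference $R=H-\tilde H$ satisfies $\abs R+\abs{\nabla R}^2\le Cn\eins_{\abs{\bar x-p}>\epsilon/2}$.

Use Lemma \ref{lem:hardy} with $\Lambda=\cI$ and $h_i=\bar x-p$, for which $Z\ge c(\bar x-p)^2-O(1/n)$. Apply it to $fu$ with $u=\min\{1,(4\abs{\bar x-p}/\epsilon-1)_+\}$. Since $\abs{\nabla u}^2\le C/n$, we get $n\IE_\mu f^2u^2\le C\IE_\mu\abs{\nabla f}^2+Cn^{-1}\IE_\mu f^2$. Lemma \ref{lem:transfer} completes the proof.
\end{proof}

\section{Proofs of the mixing time results}\label{sec:proofmix}

\begin{proof}[Proof of Theorem \ref{thm:mlsi}]
Combine Propositions \ref{prop:sufficient}, \ref{prop:necessary} and \ref{prop:vw} with \eqref{eq:implications}.
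\end{proof}

As in \cite{BBS11}, we analyze the dynamics through a burn-in followed by a contraction. Here the burn-in comes from the LSI, and the contraction is that of Lemma \ref{lem:bochner}. For random variables, $\norm\cdot_k$ denotes the $L^k$ norm.

\begin{lemma}\label{lem:burnin}
Assume \textup{(U)}. Let $k$ be even with $\log n\le k\le n$, and let $\delta>0$. Suppose that the law of $X_0$ is at most $e^{\delta^2n^2}\mu$ pointwise, and that $\norm{d_a(X_0)}_k\le\delta$ for all $a$. Then, with constants independent of $k$ and $\delta$,
\[
\norm{\Delta(X_t)}_k\le C\big(\delta e^{-ct}+\sqrt{k/n}\big)\qquad\text{for all }t\ge0 .
\]
\end{lemma}

\begin{proof}
Let $f$ be the $\mu$-density of $X_0$. The uniform LSI implies hypercontractivity \cite[Theorem 3.5]{DSC96}. In dual form it gives, with $q=1+e^{-ct}$,
\[
\norm{P_tf}_{L^2(\mu)}\le\norm f_{L^q(\mu)}\le\exp(\delta^2n^2e^{-ct}).
\]
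By the Cauchy--Schwarz inequality and \eqref{eq:equilibrium}, $\IE\exp(c'n^2\theta(X_t)^2)\le\exp(\delta^2n^2e^{-ct}+Cn)$. If $Z\ge0$ and $\IE e^Z\le e^b$, then $\norm Z_k\le b+k$. After decreasing $c$, we conclude that
\[
\norm{\theta(X_t)}_k\le C(\delta e^{-ct}+n^{-1/2}).
\]
The process $d_a(X_t)$ makes jumps of size $1/n$ at total rate at most $n$. Taylor's formula and \eqref{eq:drift} give
\[
L(d_a^k)\le-ck\,d_a^k+Ck\,\theta\abs{d_a}^{k-1}+k^2n^{-1}(\abs{d_a}+1/n)^{k-2}.
\]
Put $u(t)=\norm{d_a(X_t)}_k$. Suppose $u\ge C_1\sqrt{k/n}$, with $C_1\ge1$. Then $u\ge k/n$, and the expectation of the last term is at most $ek^2n^{-1}u^{k-2}\le eku^k/C_1^2$. For large $C_1$, H\"older's inequality thus gives $u'\le-\frac c2u+C\norm{\theta(X_t)}_k$ whenever $u\ge C_1\sqrt{k/n}$. Integrating, and decreasing $c$ again, we find $u(t)\le C(\delta e^{-ct}+\sqrt{k/n})$. Passing to the maximum over $a$ costs a factor $n^{1/k}\le e$.
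\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cutoff}]
Throughout, $t\le n^{1/3}$.

\emph{Step 1: the gradient estimate.} Since $\mu(x)\ge e^{-Cn^2}$, Lemma \ref{lem:burnin} applies to every deterministic starting point, with $\delta$ a constant. As $\Delta\le2$, we get for all $k\ge1$
\[
\Big\lVert\int_0^t\Delta(X_s)\,ds\Big\rVert_k\le C+Ct\sqrt{(k+\log n)/n}\le C\sqrt k .
\]
So each exponential moment of this integral is bounded, uniformly in $n$ and in the starting point. The largest eigenvalue of $A_*$ is $1-\lambda$, and $\sum_fA_{ef}^2=O(1/n)$. By \eqref{eq:Astar}, $\kappa\ge\lambda-C\Delta$. Lemma \ref{lem:bochner} and the Cauchy--Schwarz inequality now give
\begin{equation}\label{eq:decay}
\abs{\nabla P_tf}(x)\le Ce^{-\lambda t}\big(\IE_x\abs{\nabla f}^4(X_t)\big)^{1/4}.
\end{equation}
We also use the identity
\begin{equation}\label{eq:localvar}
P_t(f^2)-(P_tf)^2=\int_0^tP_s\Big(\sum_e\abs{\pi_e-x_e}\,(\partial_eP_{t-s}f)^2\Big)ds .
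\end{equation}

\emph{Step 2: the upper bound.} Let $0\le f\le1$. Since $\kappa\ge-C$, Lemma \ref{lem:bochner} gives $P_s\abs{\nabla P_{1-s}f}^2\ge c\abs{\nabla P_1f}^2$ for $s\le1$. By \eqref{eq:localvar}, $\abs{\nabla P_1f}\le C$. Then \eqref{eq:decay} gives $\abs{\nabla P_tf}\le Ce^{-\lambda t}$ for $t\ge1$.

Extend $P_tf$ multilinearly to $[0,1]^\cI$. At every point, the gradient of the extension is an average of discrete gradients, so it obeys the same bound. The cube has Euclidean diameter $\sqrt N$. Hence the oscillation of $P_tf$ is at most $Cne^{-\lambda t}$, and so is $d_n(t)$. For $t<1$ the bound is trivial.

\emph{Step 3: the lower bound.} We use an approximate eigenfunction, in the spirit of Wilson's method \cite{Wil04}. There is a unit vector $w$ with $A_*w=(1-\lambda)w$ and $\sum_e\abs{w_e}\ge cn$. To find it, take $h,h'\in\{0,\pm1\}^n$ with disjoint supports, each with $\lfloor n/4\rfloor$ entries of either sign. The vectors
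\[
(1)_{ab},\qquad(h_a+h_b)_{ab},\qquad(h_ah_b'+h_a'h_b)_{ab}
\]
are eigenvectors of $A_*$ for $\phi'(p)$, $\psi'(p)$ and $0$. Normalize the appropriate one.

Let $f=\skal{w,x}$. By \eqref{eq:commute} and \eqref{eq:Astar},
\begin{equation}\label{eq:approxeigen}
\abs{\nabla(L+\lambda)f}=\abs{(A-A_*)w}\le C\Delta .
\end{equation}
Since $e^{\lambda t}P_tf=f+\int_0^te^{\lambda s}P_s(L+\lambda)f\,ds$, estimate \eqref{eq:decay} gives
\begin{equation}\label{eq:duhamel}
\abs{e^{\lambda t}\nabla P_tf(x)-w}\le C\int_0^t\big(\IE_x\Delta(X_s)^4\big)^{1/4}ds .
\end{equation}

Let $x^*_e=\eins_{w_e>0}$ and $X\sim\mu$. For $z\in[0,1]$, obtain $X^z$ from $X$ by setting each coordinate to $x_e^*$ independently with probability $z$. A move from $x$ to a graph $y$ at Hamming distance $j$ has probability at most $z^j$, and $\mu(x)\le C^j\mu(y)$. So the law of $X^z$ is at most $(1+Cz)^N\mu$. By \eqref{eq:subgauss}, \eqref{eq:equilibrium} and binomial concentration, $\norm{d_a(X^z)}_k\le z+C\sqrt{k/n}$. Thus Lemma \ref{lem:burnin} applies to $X_0=X^z$, with $k=2\lceil\log n\rceil$ and $\delta=C(\sqrt z+\sqrt{k/n})$. Together with \eqref{eq:duhamel} and Jensen's inequality, it gives
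\[
\IE\abs{e^{\lambda t}\nabla P_tf(X^z)-w}\le C\sqrt z+o(1),
\]
uniformly in $t$ and $z$. Given $X$, the coordinates of $X^z$ are independent with mean vector $X+z(x^*-X)$. Therefore
\begin{align*}
\frac d{dz}\IE P_tf(X^z)&=\IE\skal{x^*-X,\nabla P_tf(X^z)}\\
&\ge e^{-\lambda t}\Big(\alpha\sum_e\abs{w_e}-\sqrt N\big(C\sqrt z+o(1)\big)\Big).
\end{align*}
Integrate from $0$ to a small constant. Since $X^0\sim\mu$, there is a graph $x$ with $P_tf(x)-\IE_\mu f\ge cne^{-\lambda t}$. The variance of $f$ is bounded under $\mu$ by \eqref{eq:subgauss}. It is bounded under $P_t(x,\cdot)$ by \eqref{eq:localvar} and \eqref{eq:decay}. Chebyshev's inequality gives $d_n(t)\ge1-Cn^{-2}e^{2\lambda t}$. The formula for $\tmix(\epsilon)$ follows from the two bounds.

\emph{Step 4: the spectral gap.} Apply \eqref{eq:decay} with $t=n^{1/3}$ to a non-constant eigenfunction, and take the maximum over $x$. This shows that the gap is at least $\lambda-O(n^{-1/3})$. Now let $f=\skal{w,x-\IE_\mu x}$. By the Poincar\'e inequality, \eqref{eq:approxeigen} and Lemma \ref{lem:burnin}, $\IE_\mu((L+\lambda)f)^2\le C\IE_\mu\Delta^2=o(1)$. Hence $\cE(f,f)=\lambda\Var_\mu(f)+o(1)$. As $\cE(f,f)\ge\alpha/2$, the gap is at most $\lambda+o(1)$.
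\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
(1) Clearly (U) implies subcriticality. Conversely, assume subcriticality. Then $\phi(q)<q$ for $q>p$, and $\phi(q)>q$ for $q<p$. The map $T$ is monotone. So if $W=T(W)$ has essential supremum $q$, then $q\le\phi(q)$, that is, $q\le p$. The essential infimum is at least $p$ for the same reason. This proves (U1). Comparing the definitions term by term shows that $\psi(q)$ lies between $p$ and $\phi(q)$. This gives (U3) and $0\le\psi'(p)\le\phi'(p)$.

Now suppose that $\bb$ is not subcritical, and put $h=n^{-1/6}$. Let $p_-\le p_+$ be the extreme fixed points of $\phi$. They satisfy $\phi'(p_\pm)\le1$. If $p_-<p_+$, set $q_\pm=p_\pm$. Otherwise $\phi'(p_+)=1$, and we set $q_\pm=p_+\pm2h$. In both cases $q_+-q_-\ge4h$ for large $n$, and Taylor's formula gives
\[
\phi(q)\ge q-C_0h^2\ \text{ on }[q_+-h,q_+],\qquad\phi(q)\le q+C_0h^2\ \text{ on }[q_-,q_-+h].
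\]
Put $b=(C_0+1)h^2$, $q(t)=q_+-bt$ and $t_*=h/b$. Start the Glauber dynamics from $X_0\sim G(n,q_+)$. Define a second process with $Y_0=X_0$, in which an edge updated at time $t$ is present with probability $q(t)-b$. Drive both processes by the same clocks and the same uniform variables. Then $Y_t\sim G(n,q(t))$ for $t\le t_*$.

We have $\IE\partial_eH(Y_t)=2\Phi(q(t))+O(1/n)$ and $\sum_f\omega_{ef}^2=O(1/n)$. By the bounded differences inequality,
\[
\pi_e(Y_t)\ge\phi(q(t))-h^2\ge q(t)-b
\]
except with probability $e^{-cn^{1/3}}$. The expected number of updates before $t_*$ at which this fails is at most $Nt_*e^{-cn^{1/3}}=o(1)$. If there is no such update, the monotonicity of $\pi_e$ gives $X_{t_*}\ge Y_{t_*}$. So with probability $1-o(1)$, the edge density of $X_{t_*}$ is at least $q_+-\frac32h$.

In the same way, the dynamics started from $G(n,q_-)$ has edge density at most $q_-+\frac32h$ at time $t_*$, with probability $1-o(1)$. The two laws have total variation distance $1-o(1)$. Thus $d_n(t_*)\ge\frac12-o(1)$, and $\tmix\ge t_*=cn^{1/6}$.

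(2) Here $\phi$ and $\psi$ are non-increasing. So (U2) and (U3) hold, and $\lambda=1$. A fixed point $W$ of $T$ solves $\ell^{-1}(W)=2D\cH(W)$, and $(\ell^{-1})'\ge4$. Hence $U=W-p$ satisfies
\begin{equation}\label{eq:monotone}
4\norm U_2^2\le2\int\big(D\cH(W)-D\cH(p)\big)\,U .
\end{equation}
For even cycles and complete bipartite graphs $G$, the map $W\mapsto t(G,\abs W)^{1/\abs{E(G)}}$ is a norm \cite{Hat10}. So $\cH$ is concave on $\cW$. The right-hand side of \eqref{eq:monotone} is then nonpositive, and $U=0$.

(3) Let $0\le\beta_2<\frac9{16}$. The function $\ell^{-1}(q)-6\beta_2q^2$ has positive derivative, because $12\beta_2q^2(1-q)\le\frac{16}9\beta_2<1$. So the model is subcritical, and part (1) applies.

If $\beta_2<0$, then $\phi$ and $\psi$ are decreasing and only (U1) needs proof. View kernels as operators on $L^2[0,1]$, and write $\circ$ for composition. Then $D\cH(W)-D\cH(p)=3\beta_2(W\circ U+U\circ p)$. Nonnegative constant kernels are positive semidefinite, and $\norm{W-\frac12}_\op\le\frac12$. So the spectrum of $W$ is bounded below by $-\frac12$, and
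\[
\int(W\circ U+U\circ p)\,U=\tr(U\circ W\circ U)+\tr(U\circ p\circ U)\ge-\tfrac12\norm U_2^2 .
\]
Now \eqref{eq:monotone} gives $4\norm U_2^2\le3\abs{\beta_2}\norm U_2^2$. Hence $U=0$ if $\abs{\beta_2}<\frac43$.
\end{proof}

\section{Proofs of the concentration of measure results}\label{sec:proofcom}

\begin{proof}[Proof of Theorem \ref{thm:lsi}]
Proposition \ref{prop:sufficient} gives $(1)\Rightarrow(2)$. By \eqref{eq:implications}, $(2)\Leftrightarrow(3)$ and $(2)\Rightarrow(4)$. Proposition \ref{prop:necessary} gives $(4)\Rightarrow(1)$. For the vertex-weighted model, use Proposition \ref{prop:vw} instead.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:clt}]
The uniform LSI implies $\Var_\mu(g)\le C\IE_\mu\abs{\nabla g}^2$. By \eqref{eq:equilibrium} and Jensen's inequality, $\IE_\mu\theta^2\le C/n$.

We begin with the edge count. Let $w=N^{-1/2}(1,\dots,1)$, $f=\skal{w,x-\IE_\mu x}$ and $\lambda_0=1-\phi'(p)$. By \eqref{eq:row}, $\abs{\diag(v_e)w-vw}\le C\theta$. Since $Bw=0$, formula \eqref{eq:hess} and Lemma \ref{lem:counting}(2) give $\abs{\nabla^2H\,w-2\Phi'(p)w}\le C\theta$. With \eqref{eq:commute} and \eqref{eq:AV} it follows that
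\[
\abs{\nabla(L+\lambda_0)f}=\abs{Aw-\phi'(p)w}\le C\theta .
\]
The function $(L+\lambda_0)f$ is centered, so its $L^2(\mu)$ norm is $O(n^{-1/2})$.

Let $h:\IR\to\IR$ be such that $h$, $h'$ and $h''$ are bounded by a constant. Using \eqref{eq:row} again, we obtain
\begin{align*}
\lambda_0\IE_\mu fh(f)&=\cE(f,h(f))+O(n^{-1/2})\\
&=\frac1N\sum_e\IE_\mu v_e\,h'(f)+O(n^{-1/2})=v\IE_\mu h'(f)+O(n^{-1/2}).
\end{align*}
For $1$-Lipschitz test functions, the solutions of Stein's equation for $\mathcal N(0,v/\lambda_0)$ satisfy these bounds \cite[Lemma 2.4]{CGS11}. Hence $d_W(f,Z)\le Cn^{-1/2}$.

For general $G$, expand $x=p+\xi$ as in the proof of \eqref{eq:decomp}. Up to a constant, $n^{2-\abs V}N_G$ equals $(2\abs Ep^{\abs E-1}+O(1/n))\sqrt Nf$ plus a combination, with bounded coefficients, of polynomials $S_F$ where $F$ has at least two edges. Each of these satisfies $\abs{\nabla S_F}\le Cn\theta$. For non-stars this is Lemma \ref{lem:counting}(2). For $F=K_{1,k}$ it follows from $\partial_{ab}S_F=k(d_a^{k-1}+d_b^{k-1})+O(1/n)$ and \eqref{eq:norms}. Thus $\Var_\mu(S_F)\le Cn$. The normalized count therefore differs from $f$ by $O(n^{-1/2})$ in $L^2(\mu)$, which completes the proof.
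\end{proof}

\end{document}
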